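\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Cuspidal cohomology over number fields]{Cuspidal cohomology of simple groups over arbitrary number fields}
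\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any number field, and let $G$ be a simply connected simple group over $F$ of type $B$, $C$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$, or quasi-split of type $D$. We prove that some congruence subgroup of $G$ has nonzero cuspidal cohomology with trivial coefficients. Lefschetz numbers are not available over a general field. Instead we descend an Eisenstein series along a cyclic extension of $F$, and show that its term in the twisted trace formula cannot cancel, because no other term has so large a power of $2$ in its denominator.
\end{abstract}

\maketitle

\section*{\bf Outline}
\begin{description}
\item[I] Introduction
\item[II] Assumptions and notation
\item[III] Twisted conjugacy classes and orbital integrals
\item[IV] Induced representations
\item[V] Test functions in the real case
\item[VI] Test functions in the $p$-adic case
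\item[VII] The twisted trace formula
\item[VIII] The main theorems
\end{description}

\section{\bf Introduction}

Let $G$ be a semisimple group over a number field $F$. Let $\fg$ be the complexified Lie algebra of $G_\infty=G(F\otimes\bR)$, let $K_\infty$ be a maximal compact subgroup, and let $V$ be a finite dimensional representation. The cuspidal cohomology
\[
H^*_{cusp}(G,V)=\bigoplus_\pi m_{cusp}(\pi)\,H^*(\fg,K_\infty;\pi_\infty\otimes V)\otimes\pi_f
\]
is the part of the cohomology of the congruence subgroups of $G$ that is represented by cusp forms. One expects that $H^*_{cusp}(G,\bC)\neq0$ for every $G$.

When $G_\infty$ has discrete series this follows from limit multiplicity formulas \cite{Cl3}. Otherwise the cohomological representations have Plancherel measure zero, and a special reason is needed for them to occur. The general method, developed by Rohlfs--Speh \cite{RS}, Borel--Labesse--Schwermer \cite{BLS} and Barbasch--Speh \cite{BS}, is to compute the Lefschetz number of a rational automorphism of finite order whose fixed group is of equal rank. This is a severe restriction on $F$. If $F$ has a complex place and no nontrivial automorphism, then the fixed group always has a complex factor, and the method applies to no absolutely simple group over $F$. The field generated by a root of $x^5-x-1$ is an example.

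\subsection{} The main result of this paper places no condition on the field.

\begin{thmintro}[theorem \ref{t:main}]
Let $G$ be a simply connected, absolutely almost simple group over an arbitrary number field. Assume that $G$ is not of type $A$, and, if it is of type $D$, that it is quasi-split at the finite places. Then an infinite dimensional cuspidal representation of $G$ has nonzero cohomology with trivial coefficients. In particular
\[
H^*_{cusp}(G,\bC)\neq0 .
\]
\end{thmintro}

This settles the nonvanishing problem for all groups of types $B$, $C$, $E_6$, $E_7$, $E_8$, $F_4$ and $G_2$. The closest earlier result is that of Clozel \cite{Cl4}, who treated $SL(2n)$ over any number field by inducing Hecke characters. Together the two results give the following.

\begin{corintro}[corollary \ref{c:split}]
Every split, simply connected, simple group other than $SL(2n+1)$ has nonzero cuspidal cohomology over every number field.
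\end{corintro}

Theorem \ref{t:lift} is more precise. It allows nontrivial coefficients and some further groups of type $D$, and it describes the representations obtained.

\subsection{} These representations generalize the modular forms with complex multiplication. We choose a cyclic extension $E/F$, with generator $\sigma$, which comes from a CM field. In the quasi-split inner form $G^*$ of $G$ we choose a subgroup $L$ with anisotropic center which becomes a Levi subgroup over $E$. A $\sigma$-invariant Hecke character $\chi$ of $L(\bA_E)$ gives an Eisenstein series on $G^*(\bA_E)$, and this series appears in the discrete part of the twisted trace formula. For $GL(n)$ this is the starting point of automorphic induction \cite{AC}. For other groups three difficulties arise.

First, there is no strong multiplicity one theorem, so other terms with the same Hecke eigenvalues might cancel the Eisenstein term. We do not exclude such terms. We show that their coefficients have smaller $2$-adic denominators (theorem \ref{t:coeff}). It then suffices to use test functions whose twisted traces are all $2$-adic integers, and are units on the representation induced from $\chi$.

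Second, the geometric side must be stabilized without losing this integrality. Averaging over a stable class normally introduces a power of $2$ in the denominator. At a place which is tamely \emph{ramified} in $E$, however, the even part of this average is an average over a finite group of roots of unity, and so it is a projection. This leads to theorem \ref{t:ram}, our main local result.

Third, where $G$ is not quasi-split, a parameter coming from a torus may have no representation attached to it. We therefore take $L$ to be as large as the anisotropic kernel at those places. The resulting representation is then not tempered, as for the Saito--Kurokawa lift. It is tempered at the places where $G$ is not quasi-split, and so it is still cuspidal.

Only the simple form of the trace formula is used. No endoscopic classification or weighted fundamental lemma is needed.

\subsection{} Section \ref{s:not} fixes the data, and section \ref{s:orb} compares the elliptic terms of the two trace formulas. Sections \ref{s:ind} to \ref{s:padic} are local. Section \ref{s:tf} analyzes the spectral side. Section \ref{s:main} proves the main theorems, and ends with remarks on earlier work and on the cases left open.

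\section{\bf Assumptions and notation}\label{s:not}

\subsection{} From now on $G$ is simply connected, absolutely almost simple, and not of type $A$. Let $X$, $\Delta$ and $W$ be its weight lattice, simple roots and Weyl group. Let $w_0$ be the longest element and $\rho$ the half sum of the positive roots. The Galois group acts on $\Delta$ through a faithful quotient $\Gamma=\Gal(F'/F)$. For a finite place $v$, let $J_v\subset\Delta$ be the set of simple roots of a minimal Levi subgroup of $G$ over $F_v$. We assume:

\begin{description}
\item[(H)] There is a $\Gamma$-stable subset $J\subsetneq\Delta$ such that every $J_v$ is $\emptyset$ or $J$, and some $J_v$ is $J$. In type $D_n$ with $n$ odd, $J=\emptyset$.
\end{description}

Outside type $D$ this is automatic, by the tables in \cite{Ti}. In Bourbaki's numbering, the only nonempty $J_v$ are $\{\alpha_n\}$ for $B_n$, $\{\alpha_1,\alpha_3,\dots\}$ for $C_n$, $\{\alpha_2,\alpha_5,\alpha_7\}$ for $E_7$, and $J_1=\{\alpha_1,\alpha_3,\alpha_5,\alpha_6\}$ for $E_6$.

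Fix a dominant weight $\lambda$ which is orthogonal to $J$ and fixed by $\Gamma$ and by $-w_0$. The main case is $\lambda=0$. Let $V$ be the tensor product, over all embeddings $F\to\bC$, of the representations of highest weight $\lambda$. It is self-dual.

\subsection{}\label{ss:w} We define an element $w\in W^\Gamma$, of even order $d$.

\begin{enumerate}
\item[(a)] If $-1\in W$, then $w=-1$ and $d=2$.
\item[(b)] In type $D_n$ with $n$ odd, write $n-1=md/2$ with $m$ odd and $d$ a power of $2$. Then $w$ is the product of $m$ negative cycles of length $d/2$ on the first $n-1$ coordinates, and of the sign change of the last coordinate.
\item[(c)] In type $E_6$, put $y=s_1s_3s_6s_5$, which has order $3$. Then $w=w_0y$ and $d=6$. The element $w$ is $-1$ on the orthogonal complement of $J_1$. On the span of $J_1$ it interchanges the two factors $A_2$, and has characteristic polynomial $(t^2+t+1)(t^2-t+1)$.
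\end{enumerate}
In each case $w$ has no fixed vector, $w^{d/2}=w_0$, and $w$ preserves the span of $J$.

\subsection{} Choose two large primes $p_1,p_2\equiv1\pmod d$ which split completely in $F'$, and above which $G$ is split. By the Grunwald--Wang theorem there is an imaginary cyclic extension $E_0/\bQ$ of degree $d$ with the following properties.
\begin{enumerate}
\item Each prime below a place $v$ with $J_v\neq\emptyset$ splits completely.
\item There is one prime above each $p_i$. Its ramification index is $d$ in cases (a) and (b), and $2$ in case (c).
\end{enumerate}
The special case of that theorem does not arise, because $J=\emptyset$ in case (b). By (2), $E_0$ and $F'$ are linearly disjoint. Put $E=FE_0$ and $E'=F'E_0$, and choose a generator $\sigma$ of $\Gal(E/F)$. Then $\Gal(E'/F)=\langle\sigma\rangle\times\Gamma$. Fix a place $u_i$ of $F$ above $p_i$. We write $E_v=E\otimes F_v$, and call $v$ \emph{split} if it splits completely in $E$.

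\subsection{} Every cocycle with values in $W$ comes from a maximal torus of the quasi-split group $G^*$ \cite{Ra}. Let $T$ be a torus for the cocycle $\sigma\mapsto w$. Thus $\sigma$ acts on $X=X^*(T)$ by $w$, and $\Gamma$ acts through $\Delta$. The standard parabolic subgroup $P$ of type $J$ is defined over $E$, and its Levi component $L\supset T$ is defined over $F$. In case (c) we define $P_1$ and $L_1$ in the same way from $J_1$.

Put $D=L/L_{der}$. Over $E$, both $T$ and $D$ are products of tori $\Res_{E''/E}\mathbb G_m$ with $E''\subset E'$. Let $\omega\in X^*(L)$ be the sum of the positive roots outside $L$. Its stabilizer in $W$ is $W_L$. In cases (b) and (c) it lies in $2X$. For a Levi subgroup $M$ over $E$, we write $A_M$ for the $E$-split component of its center, and $\mathfrak a_M=X_*(A_M)\otimes\bR$.

\subsection{} Let $\mu_0$ be a unitary Hecke character of $E_0$ which is $z/|z|$ at one infinite place and trivial at the others. In case (a) we also require that its restriction to $\bA_\bQ^\times$ be the quadratic character of $E_0/\bQ$. Put $\mu=\mu_0\circ N_{E/E_0}$, and let $N$ denote the norm for $E/F$. Define a Hecke character of $D(\bA_E)$ by
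\[
\chi^0=\mu\circ(2\lambda+\omega)\ \text{ in case (a)},\qquad \chi^0=\mu\circ(\lambda+\omega/2)\circ N\ \text{ otherwise}.
\]
We shall use characters of $L(\bA_E)$ of the form
\begin{equation}\label{e:chi}
\chi=\chi^0\cdot(\beta\circ N),
\end{equation}
where $\beta$ is a Hecke character of $D(\bA_E)$ of finite order. The restrictions of $\beta$ to the maximal compact subgroups at finitely many finite places can be prescribed at will. The character $\chi$ is $\sigma$-invariant. Above each infinite place of $F$ there is a place of $E$ at which
\begin{equation}\label{e:inf}
\chi=(z/\bar z)^{\lambda+\omega/2}.
\end{equation}
We write $I(\chi)$ for the normalized induction from $P$, both locally and globally.

\subsection{} Let $\Pi$ be an irreducible $\sigma$-stable representation of $G^*(E_v)$. We extend it to $G^*(E_v)\rtimes\langle\sigma\rangle$, and put $\tr\wt\Pi(\phi)=\tr(\Pi(\phi)\Pi(\sigma))$. On the regular set this distribution is a function $\Theta_\Pi(\delta\sigma)$. Another extension multiplies it by a root of unity.

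Fix an extension to $\bC$ of the $2$-adic valuation, with valuation ring $\cO$ and maximal ideal $\fm$. A complex number is \emph{integral} if it lies in $\cO$, and a \emph{unit} if it lies in $\cO\smallsetminus\fm$.

\section{\bf Twisted conjugacy classes and orbital integrals}\label{s:orb}

\subsection{} The norm of $\delta\in G^*(E_v)$ is $N\delta=\delta\sigma(\delta)\cdots\sigma^{d-1}(\delta)$. We call $\delta$ regular if $N\delta$ is regular semisimple. Let $c$ be a regular semisimple geometric conjugacy class defined over $F_v$. It determines an $F_v$-torus $T_c$. This torus is the centralizer of any $\gamma\in G(F_v)$ in $c$, and the twisted centralizer of any $\delta$ with $N\delta\in c$.

Using one Haar measure on $T_c(F_v)$, we form the orbital integrals $O_\gamma(f)$ and the twisted orbital integrals $O_\delta(\phi)$. Let $SO_c(f)$ and $SO_c(\phi)$ be their sums over the rational classes belonging to $c$. An empty sum is zero. The functions $\phi\in C_c^\infty(G^*(E_v))$ and $f\in C_c^\infty(G(F_v))$ are \emph{associated} if $SO_c(\phi)=SO_c(f)$ for all $c$.

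The following facts are known when $v$ is finite and $G$ is quasi-split at $v$.
\begin{enumerate}
\item Every $\phi$ is associated to some $f$ \cite[Th.~3.3.1]{La}.
\item If $G$ and $E$ are unramified at $v$, then the units of the spherical Hecke algebras are associated \cite{Ko2}.
\item If $v$ is split, then $\phi_1\otimes\dots\otimes\phi_d$ is associated to $\phi_1*\dots*\phi_d$.
\end{enumerate}

Adapting a term of Labesse, we call a function \emph{stabilizing} if it is supported on regular elements with anisotropic centralizer, and its orbital integrals depend only on $c$. At a finite place where $G$ is quasi-split, a stabilizing $\phi$ is associated to a stabilizing $f$. Indeed, orbital integrals can be prescribed freely on compact open sets of regular classes.

\subsection{} The next result is a special case of the stabilization in \cite{Ko1} and \cite{La}. We write $\tau(T_c)$ for the Tamagawa number, and use Tamagawa measures on the tori.

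\begin{proposition}\label{p:geom}
Let $\phi=\otimes\phi_v$ and $f=\otimes f_v$ be associated at every place. Suppose that $\phi_u$ and $f_u$ are stabilizing at a finite place $u$. Then
\[
\sum_\delta\tau(T_c)\,O_\delta(\phi)=\sum_\gamma\tau(T_c)\,O_\gamma(f),
\]
where $\delta$ and $\gamma$ run over the regular elliptic twisted classes of $G^*(E)$ and the regular elliptic classes of $G(F)$.
\end{proposition}

\begin{proof}
Fix a class $c$ defined over $F$. We may assume that $T_c$ is anisotropic at $u$. We show that on each side the contribution of $c$ is $\prod_vSO_c$.

Let $H$ be $\Res_{E/F}G^*$ or $G$, and let $Y$ be the variety of those $\delta$ or $\gamma$ which belong to $c$. It is homogeneous under the simply connected group $H$, with stabilizer $T_c$. If $Y$ has no adelic point, then both quantities vanish. Otherwise $Y$ has a rational point, because $T_c$ is anisotropic at one place \cite[Th.~7.3]{Bo}.

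Over $F$ or $F_v$, the rational orbits on $Y$ are then parametrized by the kernel of $H^1(T_c)\to H^1(H)$. By the Hasse principle for $H$, a global class lies in this kernel if it does so locally. At $u$ the kernel is all of $H^1(F_u,T_c)$.

Let $\mathcal K$ be the finite group of Galois coinvariants of $X_*(T_c)$. By Tate--Nakayama duality the sequence
\[
H^1(F,T_c)\longrightarrow\bigoplus_vH^1(F_v,T_c)\longrightarrow\mathcal K
\]
is exact, and $H^1(F_u,T_c)$ maps onto $\mathcal K$. By Ono's formula the kernel of the first map has order $|\mathcal K|/\tau(T_c)$. So the contribution of $c$ is $|\mathcal K|$ times the sum of the orbital integrals over the adelic orbits with trivial image in $\mathcal K$. The orbital integral at $u$ is the same for all local orbits. Hence this is the sum over all adelic orbits, which is $\prod_vSO_c$.
\end{proof}

\section{\bf Induced representations}\label{s:ind}

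Let $k$ be a completion of $E$ at a finite place, and let $W_k\subset W$ be the relative Weyl group. A unitary character $\chi$ of $L(k)$ is \emph{regular} if $x\chi\neq\chi$ on $T(k)$ for all $x\in W_k\smallsetminus W_L$. It is \emph{strongly regular} if this holds on the maximal compact subgroup of $T(k)$. We write $xL$ for $xLx^{-1}$, and $W(M)=N_{G^*}(M)/M$.

\begin{lemma}\label{l:levi}
Let $\chi$ be regular. Then $I(\chi)$ is irreducible. Suppose that it occurs in $\Ind_M^{G^*}\tau$, where $M\supset T$ is a Levi subgroup and $\tau$ is irreducible and unitary. Then:
\begin{enumerate}
\item there is $x\in W_k$ such that $xL\subset M$ and $\tau$ has an exponent with unitary part $x\chi$;
\item no nontrivial element of $W(M)$ fixes $\tau$;
\item if $M=xL$, then $\tau=x\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the geometric lemma, the exponents of $I(\chi)$ along a Borel subgroup $B\supset T$ are the characters $x\chi\cdot\delta_{B\cap xL}^{-1/2}$, one for each $x\in W_k$ modulo $W_L$. Their unitary parts are distinct. By Frobenius reciprocity every summand of the unitary representation $I(\chi)$ has the exponent with $x=1$ along a Borel subgroup of $P$. So there is only one summand.

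The class of $\Ind\tau$ does not depend on the parabolic subgroup $Q$ with Levi component $M$. Hence $\tau$ is a quotient of the Jacquet modules of $I(\chi)$ along both $Q$ and its opposite $\bar Q$. Fix a Borel subgroup $B_M\supset T$ of $M$ and an exponent of $\tau$ along it. This is an exponent of $I(\chi)$ along both of the Borel subgroups $B\subset Q$ and $B'\subset\bar Q$ which contain $B_M$. Comparing unitary parts shows that the same $x$ occurs for both. Comparing absolute values gives $B\cap xL=B'\cap xL$. Therefore $xL\subset M$.

An element of $W_k$ which normalizes $M$ and fixes $\tau$ takes $x\chi$ to a $W_M$-conjugate. It therefore lies in $W_M\cdot xW_Lx^{-1}=W_M$. Finally, if $M=xL$, then $\tau$ and the character $x\chi$ are constituents of one Jacquet module, and they share an exponent which occurs only once.
\end{proof}

\begin{lemma}\label{l:const}
At every finite place $v$ of $F$, the representation $I(\chi_v)$ has a $\sigma$-stable constituent of multiplicity one.
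\end{lemma}

\begin{proof}
Fix a Whittaker datum defined by an $F_v$-pinning and a character of $E_v$ which factors through the trace. It is $\sigma$-invariant. The representation induced from the twist by $\chi_v$ of the Steinberg representation of $L(E_v)$ has exactly one generic constituent, counted with multiplicity. This constituent is $\sigma$-stable. Now apply the involution of \cite{Au}, which commutes with $\sigma$ and with induction.
\end{proof}

\section{\bf Test functions in the real case}\label{s:real}

\subsection{} Let $v$ be an infinite place. For a Langlands parameter $\psi$ of $G^*(F_v)$, let $S_\psi$ be the sum of the characters of the standard modules attached to $\psi$. It is a function of the regular class $c$. We use two theorems, both trivial if $v$ is complex.

The function $S_\psi\circ N$ is, up to a root of unity, the twisted character of the standard module attached to the base change of $\psi$. This is the theorem of Clozel \cite{Cl1} for tempered $\psi$, and follows in general by analytic continuation. On $G(F_v)$, the function $S_\psi$ is up to sign the sum of the standard characters of $G(F_v)$ attached to $\psi$, and is zero if there are none \cite{Sh1}.

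By the Weyl integration formulas, associated functions satisfy
\begin{equation}\label{e:spec}
\int\phi\cdot(S_\psi\circ N)=\int f\cdot S_\psi
\end{equation}
for all $\psi$. Conversely, if \eqref{e:spec} holds for all tempered $\psi$, then $\phi$ and $f$ are associated. Indeed both have transfers to $G^*(F_v)$ \cite{Sh1}, \cite{Sh2}, and there the stable tempered characters determine the stable orbital integrals \cite{Sh1}.

The infinitesimal character of a $\sigma$-stable $\Pi$ is the base change of a unique infinitesimal character $\nu(\Pi)$ of $G(F_v)$. By \eqref{e:inf}, $\nu(I(\chi_v))$ is the infinitesimal character $\nu_0$ of $V$. The representation $I(\chi_v)$ is irreducible: it is a product of the cohomological representations of $G^*(\bC)$ described in \cite{En}.

\begin{proposition}\label{p:arch}
There are associated functions $\phi_v,f_v$ such that $\tr\wt\Pi(\phi_v)$ is integral for every irreducible $\sigma$-stable $\Pi$ with $\nu(\Pi)=\nu_0$, and is a unit for $\Pi=I(\chi_v)$.
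\end{proposition}

\begin{proof}
Suppose that $v$ is complex. Only finitely many irreducible representations have infinitesimal character $\nu_0$. Take $f_v$ with trace $1$ on the one whose base change is $I(\chi_v)$, and trace $0$ on the others. Take for $\phi_v$ any function with direct image $f_v$ under multiplication.

Suppose that $v$ is real. Then $\sigma$ permutes the factors of $E_v$ cyclically, and by the same use of direct images we may assume $E_v=\bC$. Put $\Lambda=\lambda+\rho$. For $x\in W$ let $I(x)$ be the standard module of $G^*(\bC)$ with parameter $z^\Lambda\bar z^{-x\Lambda}$. The $I(x)$ are a basis of the relevant Grothendieck group. The character formula for one dimensional representations of $L(\bC)$ gives
\begin{equation}\label{e:weyl}
I(\chi_v)=\sum_{x\in W_L}\pm I(x).
\end{equation}
By triangularity, the twisted character of an irreducible $\sigma$-stable $\Pi$ is a $\bZ$-linear combination of those of the $\sigma$-stable $I(x)$. Its coefficients agree modulo $2$ with the untwisted coefficients.

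If $I(x)$ is $\sigma$-stable, then its parameter is the character $e^\Lambda\circ N$ of a real maximal torus of $G^*$. Here $e^\Lambda$ is algebraic, as $G^*$ is simply connected. So $I(x)$ is the base change of a parameter $\psi_x$ attached to this torus and to $\Lambda$. The parameter $\psi_1$ is that of the fundamental series.

Let $H$ be a fundamental Cartan subgroup of $G(\bR)$. It is connected, because $G(\bR)$ is. On $H$ the function $S_{\psi_x}$ vanishes unless $\psi_x$ is attached to $H$. In that case its numerator is a nonzero combination of exponentials $e^{\Lambda'}$ for which $e^{\Lambda'}\circ N$ is conjugate to the parameter of $I(x)$. Different $x$ give different exponentials. Hence there is $f_v$, supported on conjugates of regular elements of $H$, such that $\int f_vS_{\psi_x}$ is $1$ for $x=1$ and $0$ otherwise.

Since $H$ is connected, all classes meeting the support of $f_v$ are norms. The norm is a submersion on the regular set, so $f_v$ is associated to some $\phi_v$ with regular support. By \eqref{e:spec}, $\tr\wt\Pi(\phi_v)$ is, up to a root of unity, the twisted coefficient of $I(1)$ in $\Pi$. This is an integer, and by \eqref{e:weyl} it is odd for $I(\chi_v)$.
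\end{proof}

\subsection{} We separate infinitesimal characters as in \cite[Ch.~2, \S15]{AC}. All the infinite places are now taken together.

\begin{lemma}\label{l:sep}
Consider an identity
\[
\sum_\Pi b(\Pi)\tr\wt\Pi(\phi_\infty)=\sum_\pi b'(\pi)\tr\pi(f_\infty),
\]
in which the representations are unitary, and only finitely many have infinitesimal character in a given bounded set. Suppose that it holds, with absolute convergence, for all $K$-finite associated pairs. Then the sums of the terms with infinitesimal character $\nu_0$ are equal, for every associated pair.
\end{lemma}

\begin{proof}
Let $(\phi,f)$ be associated. Let $\alpha$ be a Paley--Wiener function of the infinitesimal character, rapidly decreasing in the imaginary directions. On tempered representations, multiply the traces of $\phi$ and $f$ by $\alpha(\nu)$ if $\|\mathrm{Re}\,\nu\|\le\|\nu_0\|$, and by $0$ otherwise. This leaves finitely many families of induced representations, and respects the linear relations between their characters. By the invariant Paley--Wiener theorems \cite{CD}, \cite{DM} (see also \cite[1.4]{Wp}), the results are the traces of $K$-finite functions $\phi_\alpha$ and $f_\alpha$. They are associated, by \eqref{e:spec}. The same construction applies to $\alpha=1$.

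By analytic continuation, the traces of $\phi_\alpha$ and $f_\alpha$ on any irreducible representation are $\alpha(\nu)$ times those of $\phi_1$ and $f_1$. The latter agree with those of $\phi$ and $f$ when $\nu=\nu_0$. So the identity gives $\sum_\nu\alpha(\nu)x_\nu=0$, where $\sum|x_\nu|<\infty$ and $x_{\nu_0}$ is the difference in question.

The $\nu$ that occur have bounded real part, by unitarity and $K$-finiteness. Take $\alpha$ with $\alpha(\nu_0)=1$. Then $|\alpha(\nu)|\le1/2$ for all but finitely many of them. Multiply $\alpha^n$ by an invariant polynomial which is $1$ at $\nu_0$ and vanishes at the other exceptions, and let $n\to\infty$. We get $x_{\nu_0}=0$.
\end{proof}

\section{\bf Test functions in the $p$-adic case}\label{s:padic}

\subsection{The ramified places} Let $u$ be $u_1$ or $u_2$. Put $k=F_u=\bQ_p$ and $k'=E_u$, which is a field. The torus $T$ is split over $k'$ and anisotropic over $k$. So $\chi_u$ depends only on the restriction of $\beta$ to the compact group $D(k)$.

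\begin{theorem}\label{t:ram}
This restriction can be chosen so that $\chi_u$ is regular and there is a stabilizing function $\phi_u$ with the following property. The number $\tr\wt\Pi(\phi_u)$ is integral for every irreducible $\sigma$-stable $\Pi$, and is a unit for $\Pi=I(\chi_u)$.
\end{theorem}

Let $\gamma\in T(k)$ be a regular norm. The twisted classes with norm $\gamma$ are represented in $T(k')$, and form a torsor under
\[
H^1(k,T)=\{t\in T(k'):Nt=1\}/(\sigma-1)T(k')\cong X_*(T)/(w-1)X_*(T).
\]
Let $S\Theta_\Pi(\gamma)$ be the average of $\Theta_\Pi(\delta\sigma)$ over these classes.

Let $U$ be a small open pro-$p$ subgroup of $T(k)$. Take $\phi_u$ supported on the classes with norm in $\gamma U$, and with the same orbital integral on all of them. It is stabilizing. By the Weyl integration formula we can scale it so that $\tr\wt\Pi(\phi_u)$ is the average of the locally constant function $S\Theta_\Pi$ over $\gamma U$. This average involves only division by powers of $p$. It therefore suffices to show that $S\Theta_\Pi$ is always integral, and that $S\Theta_{I(\chi_u)}(\gamma)$ is a unit for some $\gamma$ and some regular $\chi_u$.

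\subsection{Integrality} Put $Z=T$ in cases (a) and (b), and let $Z$ be the connected center of $L_1$ in case (c). Then $Z$ is split by a totally ramified cyclic extension, whose degree $e$ is a power of $2$ dividing $p-1$. Let $\boldsymbol\mu$ be the group of roots of unity of $2$-power order in $k$, and put
\[
C=X_*(Z)\otimes\boldsymbol\mu\subset T(k').
\]
Then $\sigma$ acts on $C$ by $w$. Since $w$ has no fixed vector, the elements of $C$ have norm $1$.

\begin{lemma}\label{l:int}
The group $C$ maps onto the $2$-primary part of $H^1(k,T)$, and $S\Theta_\Pi(\gamma)$ is integral for all $\Pi$ and $\gamma$.
\end{lemma}

\begin{proof}
Put $Y=X_*(Z)$, and take Tate cohomology for the cyclic group of order $e$. We have $\widehat H^{-2}(Y)=\widehat H^0(Y)=0$. The valuation sequence therefore shows that $\widehat H^{-1}(Y\otimes\mathrm{units})$ injects into $H^1(k,Z)$. The former group is $(Y/(w-1)Y)\otimes\boldsymbol\mu$, a quotient of $C$. Since $e$ kills $Y/(w-1)Y$, it has the same order as $H^1(k,Z)$. So $C$ maps onto $H^1(k,Z)$.

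In case (c), the sum of $Y$ and the coroot lattice of $L_1$ has index $3$ in $X_*(T)$, and $1-w$ has determinant $3$ on that lattice. Hence $H^1(k,T)$ is the product of $H^1(k,Z)$ and a group of order $3$.

It remains to see that the average of $\Theta_\Pi(\delta a\sigma)$ over $a\in C$ is integral. The element $\delta\sigma$ normalizes $C$, and $(\delta\sigma)^d=\gamma$ lies in a compact group. So there are arbitrarily small compact open subgroups $K$ normalized by $C$ and by $\delta\sigma$. For small $K$ we have $\Theta_\Pi(\delta a\sigma)=\tr(\delta a\sigma\mid\Pi^K)$. Therefore
\begin{equation}\label{e:proj}
\frac1{|C|}\sum_{a\in C}\Theta_\Pi(\delta a\sigma)=\tr(\delta\sigma\mid\Pi^{CK}),
\end{equation}
and this is a sum of roots of unity.
\end{proof}

\subsection{A parity lemma} Let $\sgn$ be the character of order $2$ of $\boldsymbol\mu$. The definition of $\chi$ shows that $\chi_u=\sgn\circ\,\omega$ on $C$. In cases (b) and (c) both sides are trivial.

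\begin{lemma}\label{l:par}
Let $\Phi$ be a set of roots, and for $\alpha\in\Phi$ let $Q_\alpha$ be an odd power of $p$. For $a\in C$ let $Q(a)$ be the product of the $Q_\alpha$ with $\alpha(a)=1$. Then all Fourier coefficients of $Q$ are integers, and the coefficient of $\sgn\circ\sum_{\alpha\in\Phi}\alpha$ is odd.
\end{lemma}

\begin{proof}
With $\xi$ running over the characters of $\boldsymbol\mu$, we have
\[
Q=\prod_{\alpha\in\Phi}\Big(1+\frac{Q_\alpha-1}{|\boldsymbol\mu|}\sum_\xi\xi\circ\alpha\Big).
\]
Each fraction is an odd integer, so each factor is congruent to $\sum_{\xi\neq1}\xi\circ\alpha$ modulo $2$. The coefficient in question thus has the parity of the number of families of nontrivial characters $(\xi_\alpha)$ with $\prod\xi_\alpha\circ\alpha=\prod\sgn\circ\,\alpha$. Inversion acts on these families. Its only fixed point is the family with all $\xi_\alpha=\sgn$.
\end{proof}

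\subsection{The induced character} Let $T^-$ be the largest subtorus of $T$ on which $w_0$ acts by inversion. It is defined over $k$, and no root is trivial on it. For $x\in W$ and $t\in T(k)$ we have
\[
N(x^{-1}tx)=e_x(t),\qquad e_x=\sum_{j=0}^{d-1}w^jx^{-1}w^{-j}.
\]
If $x\notin W_L$, then the characters $\omega\circ e_x$ and $\omega\circ e_1$ differ on $T^-$. To see this, evaluate them on the cocharacter dual to $\omega$ and use $(\omega,x^{-1}\omega)<(\omega,\omega)$.

We can therefore choose $\delta_p\in T^-(k)$ close to $1$ with two properties. First, $\alpha(\delta_p)$ has infinite order for every root $\alpha$. Second, the numbers $t_x=\omega(e_x(\delta_p))$ are such that $t_x/t_1$ has infinite order for $x\notin W_L$. The inertial involution $\sigma^{d/2}$ takes $\alpha(\delta_p)$ to its inverse. Consequently
\begin{equation}\label{e:odd}
\alpha(\delta_p)-1\ \text{ has odd valuation in }k'.
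\end{equation}

In cases (a) and (b) put $\delta=\delta_p$. In case (c), the subtorus fixed by $w_0$ is unramified, and has $p^2+p+1$ points over the residue field. Since $p$ is large, it contains an element $\delta_s$ of odd order prime to $p$ with $\alpha(\delta_s)^3\neq1$ whenever $w_0\alpha\neq-\alpha$. We put $\delta=\delta_s\delta_p$.

\begin{lemma}\label{l:value}
There are a subset $\mathcal X\subset W/W_L$ containing $1$, and integers $c_x$ with $c_1$ odd, all independent of $\beta$, with the following property. If $\chi_u$ is regular, then up to a root of unity
\[
S\Theta_{I(\chi_u)}(N\delta)\equiv\sum_{x\in\mathcal X}c_x\,\chi_u(x^{-1}\delta x)\pmod\fm .
\]
\end{lemma}

\begin{proof}
Put $\Pi=I(\chi_u)$. We use Brauer's congruence: the trace of an operator of finite order is unchanged modulo $\fm$ when it is multiplied by a commuting operator of $2$-power order.

\emph{Cases (a) and (b).} Here $\sigma$ has $2$-power order and commutes with $\delta$. By \eqref{e:proj},
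\[
S\Theta_\Pi(N\delta)\equiv\tr(\delta\mid\Pi^{CK})=\frac1{|C|}\sum_{a\in C}\Theta_\Pi(\delta a).
\]
The ordinary character of $\Pi$ at a compact regular element $t\in T(k')$ is
\[
\Theta_\Pi(t)=\sum_{x\in W/W_L}\chi_u(x^{-1}tx)\prod_{\alpha\in\Phi}|1-\alpha(x^{-1}tx)|_{k'}^{-1},
\]
where $\Phi$ is the set of positive roots outside $L$. Take $t=\delta a$. By \eqref{e:odd}, the factor for $\alpha$ is an odd power of $p$ if $\alpha(x^{-1}ax)=1$. Otherwise it is $1$. Lemma \ref{l:par} gives the result.

\emph{Case (c).} Let $k_2$ and $k_3$ be the quadratic and cubic subfields of $k'$. Then $\sigma^4$ generates the unramified extension $k'/k_2$, and acts on $X$ by $y$. The three classes of odd order in $H^1(k,T)$ are represented by elements $b\in T(k_3)$ with $N_{k_3/k}b=1$. The element $\delta b\sigma^4$ has cube $\delta^3$, and it commutes with the involution $\sigma^3$. Their product is $\delta b\sigma$. By \eqref{e:proj} and Brauer's congruence, $S\Theta_\Pi(N\delta)$ is congruent to the average of $\Theta_\Pi(\delta ba\sigma^4)$ over $a$ and $b$.

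Write $\Pi=\Ind_{P_1}^{G^*}\tau$. The group $P_1$ is defined over $k_2$, so the formula for twisted induced characters \cite{Cl2} applies to $\sigma^4$. The norm of $t=\delta ba$ for $k'/k_2$ is the regular element $\delta^3a^3$. The fixed points of $t\sigma^4$ on $G^*/P_1$ are therefore the $y$-fixed points $xP_1$ with $x\in W$. Such an $x$ normalizes $L_1$, and can be chosen to commute with $y$. Up to a root of unity we get
\[
\Theta_\Pi(t\sigma^4)=\prod_{\alpha}|1-\alpha(\delta^3a^3)|_{k_2}^{-1}\ \sum_x\Theta_\tau(t_x\sigma^4).
\]
Here $\alpha$ runs over the positive roots outside $L_1$, and $t_x\in L_1(k')$ has norm $x^{-1}\delta^3a^3x$.

The factor for $\alpha$ is $1$ unless $w_0\alpha=-\alpha$. The positive roots with this property form a positive system of type $D_4$, whose sum lies in $2X$. By \eqref{e:odd} and lemma \ref{l:par}, the average of the product over $a$ is an odd integer $c$.

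We claim that the sum over $x$ equals $\sum_{x\in\mathcal X}\chi_u(x^{-1}\delta x)$, up to a fixed root of unity, where $\mathcal X$ is the set of $y$-fixed cosets. Note first that $\chi_u=\chi_2\circ N_{k'/k_2}$ for a character $\chi_2$ of $D(k_2)$ which is trivial on $C$. If $L=L_1$, then $\tau=\chi_u$ and the claim follows.

If $L=T$, embed $L_1$ over $k_2$ in the product of $GL(3)\times GL(3)$ and a split torus, and extend $\chi_2$ to the maximal torus containing $T$. Then $\tau$ is the restriction of the base change of the representation automorphically induced from $\chi_2$. Its twisted character is the character of that representation at the norm \cite{AC}. For a regular character $\theta$ of $k'^\times$, the character of its automorphic induction to $GL(3,k_2)$ is $\pm\sum_{j=0}^2\theta(\sigma^{4j}z)$ at each unit $z$ which generates the residue extension, with a constant sign \cite{He}. This applies here by the choice of $\delta_s$, and proves the claim. We take all $c_x=c$.
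\end{proof}

\begin{proof}[Proof of theorem \ref{t:ram}]
Take $\beta=\eta\circ\omega$, where $\eta$ is a character of $p$-power order of the units of $k'$. The sum in lemma \ref{l:value} becomes
\[
\Sigma(\eta)=\sum_{x\in\mathcal X}c_x\,\chi^0_u(x^{-1}\delta x)\,\eta(t_x).
\]
Choose a finite $p$-group $\mathcal E$ of such characters which separates $t_1$ from every $t_x$ with $x\notin W_L$. Then choose $\eta_1$ so that each $\eta_1(t_x/t_1)$ has very large order. Evaluation at $\delta_p$ shows that $\chi_u$ is regular for every $\eta\in\eta_1\mathcal E$. The average of $\eta(t_1)^{-1}\Sigma(\eta)$ over this coset is the unit $c_1\chi^0_u(\delta)$. The number of terms is odd and each term is integral. So one of them is a unit.
\end{proof}

\subsection{The places where $G$ is not quasi-split} Suppose that $J_v=J\neq\emptyset$. Then $v$ is split. Put $k=F_v$, identify it with one completion of $E$, and let $\chi$ be the component there. The minimal parabolic subgroup $P_0$ of $G$ over $k$ has a Levi component $L_0$ which is an inner form of $L$. Let $\Omega$ be the set of unramified twists of $\chi$.

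\begin{proposition}\label{p:inner}
Assume that $\chi$ is strongly regular. Given finite sets of irreducible representations of $G^*(k)$ and $G(k)$, there are functions $f^*$ and $f$ on these groups with the same stable orbital integrals, and such that:
\begin{enumerate}
\item $f^*$ has trace $1$ on $I(\chi)$, and integer trace on the given representations of $G^*(k)$;
\item every given representation of $G(k)$ on which $f$ has nonzero trace is tempered.
\end{enumerate}
Their traces vanish outside two Bernstein components which depend only on $\chi$.
\end{proposition}

\begin{proof}
Let $M$ be $L$ or $L_0$, and let $A$ be the $k$-split component of its center. Let $e_M$ be Kottwitz's Euler--Poincar\'e function on $M(k)/A(k)$ \cite{Ko3}. Its regular orbital integrals are $1$ on elliptic classes and $0$ on the others. Its trace on a representation is the Euler characteristic $EP$ of the cohomology of that representation.

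Let $h\in C_c^\infty(D(k))$ transform by $\chi^{-1}$ under the maximal compact subgroup. Regard it as a function on $M(k)$, and put $h_M=he_M$. Fourier expansion on $D(k)/A(k)$ gives, for suitable measures and irreducible $\tau$,
\[
\tr\tau(h_M)=\sum_{\xi\in\Omega}\widehat h(\xi)\,EP(\tau\otimes\xi^{-1}).
\]
The sum is over those $\xi$ for which $\tau\otimes\xi^{-1}$ is trivial on $A(k)$.

Suppose that the support of $h$ lies far enough in the chamber which contracts the unipotent radical. Then $h_M$ is supported in the open set $M^+$ of contracting elements that are compact modulo the center. Conjugation maps $G(k)\times^{M(k)}M^+$ isomorphically onto an open subset of $G(k)$, and likewise for $G^*$. So there are functions $f^*$ and $f$, supported on these subsets, whose normalized orbital integrals are those of $h_L$ and $h_{L_0}$. By Casselman's theorem \cite{Ca}, their traces are the traces of $h_L$ and $h_{L_0}$ on the normalized Jacquet modules.

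The regular elliptic stable classes of $L$ and $L_0$ correspond. Each contains $|H^1(k,T_c)|$ rational classes, both in the Levi subgroup and in the whole group. Hence $f^*$ and $f$ have the same stable orbital integrals.

Choose $\widehat h$ to be $1$ at $\chi$, and $0$ at the finitely many other $\xi$ which occur for $I(\chi)$ or for the given representations. The support condition can be met afterwards, by translating $h$ by an element of $A(k)$ and rescaling. Then the traces are integers. The Jacquet module of $I(\chi)$ contains $\chi$ once, and its other constituents lie in other Bernstein components. This gives (1).

Finally, $L_0(k)/A(k)$ is compact. So a representation in (2) has the unitary character $\chi$ in its Jacquet module along $P_0$. It is therefore a constituent of $\Ind_{P_0}^G\chi$, which is tempered.
\end{proof}

\section{\bf The twisted trace formula}\label{s:tf}

\subsection{Generalities} We use the simple form of Arthur's invariant trace formula \cite[Th.~7.1]{Ar}, for $G$ and for $\Res_{E/F}G^*$ twisted by $\sigma$. The local results it requires in the twisted case are proved in \cite{KR} and \cite{DM}.

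Let $\phi$ be $K$-finite at infinity and stabilizing at $u_1$ and $u_2$. The formula states that the left side of proposition \ref{p:geom} equals
\begin{equation}\label{e:disc}
\sum_M\frac1{|W(M)|}\sum_s\frac{1}{|\det(1-s\mid\mathfrak a_M)|}\,\tr\big(\Ind_M^{G^*}L^2_{disc}(M)(\phi)\,\mathcal M(s)\big).
\end{equation}
Here $M$ runs over the Levi subgroups over $E$ up to conjugacy, and $W(M)$ is taken over $E$. The element $s$ runs over the normalizer of $M$ in $G^*(E)\sigma$, modulo $M(E)$, subject to the determinant being nonzero. The operator $\mathcal M(s)$ is the action of $s$ followed by the standard intertwining operator. These operators are unitary and multiplicative in $s$.

The expansion converges absolutely \cite{Mu}. At a given level it has finitely many terms with bounded infinitesimal character. We write it as $\sum_\Pi a(\Pi)\tr\wt\Pi(\phi)$, summed over the irreducible $\sigma$-stable representations. The untwisted formula for $G$ has the same shape, and we write it as $\sum_\pi a^G(\pi)\tr\pi(f)$.

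\subsection{The choice of $\chi$}\label{ss:chi} Fix a prime $\ell>|W|$. Only finitely many homomorphisms of lattices occur in the proof of theorem \ref{t:coeff}, and they do not depend on $\chi$. We take $\ell$ so large that two of them are equal if they are congruent modulo $\ell$.

The character $\chi|_T\circ N_{E'/E}$ of the split torus $T(\bA_{E'})$ amounts to a homomorphism
\[
h:\bA_{E'}^\times/E'^\times\longrightarrow X^*(L)\otimes U(1).
\]
It is equivariant for $\langle\sigma\rangle\times\Gamma$, with $\sigma$ acting by $w$. We choose $\beta$ in \eqref{e:chi} so that the following hold.
\begin{enumerate}
\item[(i)] Theorem \ref{t:ram} applies at $u_1$ and $u_2$.
\item[(ii)] The character $\chi$ is strongly regular above a finite set $S_0$ of split places. This set contains the places with $J_v\ne\emptyset$. For each conjugacy class of $\Gamma$, it also contains a place where $G$ is unramified and which has that Frobenius class.
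\item[(iii)] There is a finite $\ell$-group $U\subset\bA_{E'}^\times$, stable under $\Gal(E'/F)$, such that $h(U)$ is the whole $\ell$-torsion of $X^*(L)\otimes U(1)$.
\end{enumerate}

At a split place of $F$ we can prescribe $\chi$ freely on the maximal compact subgroup at one place above it. For (ii) we use $\eta\circ\omega$ with $\eta$ of large order. For (iii) take, for each element $\varpi$ of a basis of $X^*(L)$, a new place which splits completely in $E'(\zeta_\ell)$ and where $\chi^0$ is unramified. There we use $\eta\circ\varpi$ with $\eta$ of order $\ell$. Then $U$ is the product of the $\ell$-primary parts of the unit groups above these places.

Let $S$ be a finite set of finite places which contains $u_1$, $u_2$ and $S_0$, and outside which all the data are unramified. Define $\Pi^0=\otimes\Pi^0_v\subset I(\chi)$ as follows. For finite $v\notin S$ take the spherical constituent, and for $v\in S$ take a constituent given by lemma \ref{l:const}. At the infinite places, at $u_1,u_2$ and on $S_0$, the representation $I(\chi_v)=\Pi^0_v$ is irreducible. Thus $\Pi^0$ is $\sigma$-stable and occurs once in $I(\chi)$.

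\subsection{The harmonic side} Let $2^r$ be the exact power of $2$ dividing $\det(1-w\mid\mathfrak a_L)$.

\begin{theorem}\label{t:coeff}
The number $2^ra(\Pi^0)$ is a unit. Suppose that $\Pi$ agrees with $\Pi^0$ at almost all split places, and at the places of $S_0$ where $G$ is unramified. If $\Pi$ is not a constituent of $I(\chi)$, then $2^ra(\Pi)\in\fm$.
\end{theorem}

\begin{proof}
Let $\Pi$ agree with $\Pi^0$ at the stated places. Consider a standard Levi subgroup $M$, a discrete automorphic representation $\tau$ of $M$, and an element $s$ as in \eqref{e:disc}. Suppose that $s$ fixes $\tau$ and that $\Pi$ occurs in $\Ind\tau$.

By lemma \ref{l:levi} at a place of $S_0$, the stabilizer of $\tau$ in $W(M)$ is trivial. So $s$ is unique, $s^d=1$, and the sum over the orbit of $\tau$ cancels the factor $|W(M)|^{-1}$. The contribution of this orbit to $a(\Pi)$ is thus a sum of roots of unity divided by $|\det(1-s\mid\mathfrak a_M)|$. For $(L,\chi)$ we have $s=\sigma$, and for $\Pi=\Pi^0$ the sum has one term. Hence it is enough to prove:

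\medskip
\emph{If $2^r$ divides $\det(1-s\mid\mathfrak a_M)$, then $(M,\tau)$ is conjugate to $(L,\chi)$.}
\medskip

\emph{Step 1.} Restrict the central character of $\tau$ to $A_M$, and compose it with $N_{E'/E}$. This gives a homomorphism $g$ from $\bA_{E'}^\times/E'^\times$ to $X^*(A_M)\otimes U(1)$. It is equivariant, with $\sigma$ acting by $s$ and $\Gamma$ acting trivially. Let $\pr:X\to X^*(A_M)$ be the restriction map.

By \eqref{e:inf}, the stabilizer of $h$ on the identity component is $W_L$. By Hecke's equidistribution theorem, $\chi$ is therefore regular below a set of density one of places of $E'$ of degree one. Lemma \ref{l:levi} shows that a uniformizer $z$ at almost every such place satisfies
\begin{equation}\label{e:gh}
g(z)=\pr(x\,h(z))\quad\text{for some }x\in W\text{ with }xL\subset M.
\end{equation}
This is a closed condition on $(g(z),h(z))$. By equidistribution again, it holds for every id\`ele $z$.

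For fixed $x$ the solutions of \eqref{e:gh} form a subgroup. Since $\ell>|W|$, a coset of $U$ cannot be covered by $|W|$ cosets of proper subgroups of $U$. So on each coset of $U$ the relation holds with a single $x$.

Let $x$ be such an element for $U$ itself. By (iii), the map $\pr\circ x$ on $X^*(L)$ is equivariant for $\langle\sigma\rangle\times\Gamma$ modulo $\ell$. By the choice of $\ell$ it is equivariant. Since $x^{-1}A_M$ is central in $L$, this says that $x^{-1}A_M$ is a $w$-stable subtorus of $A_L$, on which $x^{-1}sx=w$.

\emph{Step 2.} In cases (a) and (b), each irreducible factor of the characteristic polynomial of $w$ takes the value $2$ at $1$. The divisibility assumption therefore forces $x^{-1}A_M=A_L$. In case (c) we have $r=2$, and it forces $x^{-1}A_M\supset A_{L_1}$. The only $w$-stable Levi subgroups between $T$ and $L_1$ are $T$ and $L_1$. So in all cases $x^{-1}M$ is $L$ or $L_1$.

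A conjugacy between two split subtori of $T$ can be realized in the relative Weyl group. We may therefore assume that $M$ is $L$ or $L_1$, and that $g=\pr\circ h$ on $U$. The element $x$ attached to any other coset of $U$ also works on $U$. So $\pr\circ x=\pr$ on $X^*(L)$, and $g=\pr\circ h$ everywhere.

If $x\notin W_M$, then $\pr(x(\lambda+\omega/2))\neq\pr(\lambda+\omega/2)$. So \eqref{e:gh} holds with such an $x$ only at a set of places of density zero. We conclude that below a set of density one of places of $E'$, the local component of $\tau$ has an exponent with unitary part $\chi$.

\emph{Step 3.} Suppose that $M=L_1$ and $L=T$. Then $\tau$ is tempered at these places, and so it is cuspidal \cite{Wa}, \cite{Cl5}. The derived group of $M$ has a factor $\Res_{E'/E}SL(3)$. Restrict $\tau$ to this factor, and extend a constituent to a cuspidal representation of $GL(3,\bA_{E'})$ \cite{HS}.

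At a set of places of density one, the Satake parameter of this representation is given, up to a scalar, by three unitary Hecke characters. The square of the absolute value of its trace then has mean value at least $3$. This is impossible, since the Rankin--Selberg $L$-function has a simple pole \cite{JS}. So $M=L$.

\emph{Step 4.} By lemma \ref{l:levi}, $\tau$ is one dimensional at some place. By strong approximation it is a character $\chi\epsilon$. By step 2, $\epsilon\circ N_{E'/E}=1$. In view of the structure of $D$, this means that $\epsilon$ is a family of characters of subgroups of $\Gamma$.

If $\epsilon\ne1$, then it is unramified and nontrivial above some place of $S_0$ where $G$ is unramified. There $\chi\epsilon=x\chi$ for some $x$, by lemma \ref{l:levi}. Strong regularity gives $x\in W_L$, a contradiction. So $\tau=\chi$.
\end{proof}

\section{\bf The main theorems}\label{s:main}

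\subsection{} We keep the notation of section \ref{s:not}, and the character $\chi$ of \ref{ss:chi}.

\begin{theorem}\label{t:lift}
Assume {\rm(H)}. There is a cuspidal automorphic representation $\pi$ of $G(\bA_F)$ such that
\[
H^*(\fg,K_\infty;\pi_\infty\otimes V)\neq0,
\]
and such that the base change of $\pi_v$ is $\Pi^0_v$ at every complex place and at almost every split finite place.
\end{theorem}

\begin{proof}
We construct associated functions $\phi$ and $f$. At the infinite places we use proposition \ref{p:arch}. At $u_1$ and $u_2$ we use theorem \ref{t:ram}, with associated stabilizing functions $f_{u_i}$. Let $S_1$ be the set of the other places of $S$ at which $G$ is quasi-split. For $v\in S_1$ fix a $\sigma$-stable compact open subgroup $K_v$ under which $\Pi^0_v$ has a fixed vector.

The functions at the remaining places will be bi-invariant under $K_v$ on $S_1$, of the type in proposition \ref{p:inner} where $J_v\neq\emptyset$, and spherical outside $S$. So only a finite set $\mathcal P$ of representations with infinitesimal character $\nu_0$ can contribute to \eqref{e:disc}.

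For $v\in S_1$ choose $\phi_v$ with twisted trace $1$ on $\Pi^0_v$, and $0$ on the other local components of members of $\mathcal P$. Let $f_v$ be associated to it. Now only a finite set $\mathcal P_G$ of representations with infinitesimal character $\nu_0$ can contribute to the formula for $G$.

Where $J_v\neq\emptyset$, apply proposition \ref{p:inner} to the local components of $\mathcal P$ and $\mathcal P_G$. Let $\phi_v$ be the tensor product of $f^*$ with idempotents which fix it. At finitely many split places outside $S$, use a spherical Hecke operator which has eigenvalue $1$ on $\Pi^0$. Choose it to kill every member of $\mathcal P$ or $\mathcal P_G$ whose eigenvalues differ from those of $\Pi^0$ at some split place outside $S$. At all other places use the units.

For $\Pi\in\mathcal P$, all the local twisted traces of $\phi$ are integral. For $\Pi^0$ they are units. If their product is nonzero, then $\Pi$ agrees with $\Pi^0$ at the places required in theorem \ref{t:coeff}. If in addition $\Pi\subset I(\chi)$, then $\Pi=\Pi^0$. By that theorem,
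\[
2^r\sum_{\nu(\Pi)=\nu_0}a(\Pi)\tr\wt\Pi(\phi)
\]
is a unit. In particular it is not zero.

Keep the finite components fixed, and let the infinite components vary. Proposition \ref{p:geom} and the two trace formulas then give an identity to which lemma \ref{l:sep} applies. Hence there is $\pi$, with infinitesimal character $\nu_0$, such that $a^G(\pi)\tr\pi(f)\neq0$. By the choice of $f$, it has the stated local components.

Apply lemma \ref{l:levi}(2) at a split place outside $S$ where $\chi$ is regular. It shows that no proper Levi subgroup contributes to $a^G(\pi)$. So $\pi$ lies in the discrete spectrum of $G$.

If $J=\emptyset$, then $\pi$ is tempered at that place. If $J\neq\emptyset$, then it is tempered at a place with $J_v=J$, by proposition \ref{p:inner}. A square integrable automorphic representation with a tempered local component is cuspidal (\cite{Wa}, \cite{Cl5}; see also \cite{BS}).

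Finally, $G_\infty$ is connected, and $\pi_\infty$ is unitary with the infinitesimal character of $V$. By \cite{SR} it is one of the modules $A_{\mathfrak q}(\lambda)$. These have nonzero cohomology with coefficients in $V^*\cong V$ \cite{VZ}.
\end{proof}

\begin{theorem}\label{t:main}
Let $G$ be a simply connected, absolutely almost simple group over an arbitrary number field. Assume that $G$ is not of type $A$, and, if it is of type $D$, that it is quasi-split at the finite places. Then an infinite dimensional cuspidal representation contributes to $H^*_{cusp}(G,\bC)$. In particular, the cuspidal cohomology of the congruence subgroups of $G$ has unbounded dimension.
\end{theorem}

\begin{proof}
Hypothesis (H) holds, and we take $\lambda=0$. Since $L\neq G^*$, the representation $\pi$ is infinite dimensional at the split places where $\chi$ is regular.
\end{proof}

\begin{corollary}\label{c:split}
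Let $G$ be split, simply connected and simple over a number field, and not isomorphic to $SL(2n+1)$. Then $H^*_{cusp}(G,\bC)\neq0$.
\end{corollary}

\begin{proof}
The group $SL(2n)$ is treated in \cite{Cl4}, and the others in theorem \ref{t:main}.
\end{proof}

\subsection{Examples} Let $G$ be of type $E_8$ over a totally imaginary field of degree $2m$. Then $J=\emptyset$, and $\pi_\infty$ is the tempered cohomological representation of $E_8(\bC)^m$. So some congruence subgroup has nonzero cuspidal cohomology in every degree from $120m$ to $128m$.

Hypothesis (H) also holds for the spin group of any quadratic form in $2n$ variables, with $n\ge4$ even. Indeed the only nonempty $J_v$ is then $\{\alpha_{n-1},\alpha_n\}$. So these groups have nonzero cuspidal cohomology over every number field as well.

\subsection*{Remarks} Base change and automorphic induction were applied to cuspidal cohomology by Labesse and Schwermer \cite{LS}, for $SL(2)$ and $SL(3)$, and then by Clozel \cite{Cl4}. The paper \cite{BLS} reaches $SL(n)$ over towers of cyclic extensions of totally real fields. Later work on $GL(n)$ includes \cite{BR} for totally real and CM fields, \cite{DR} for fields which are Galois over their maximal totally real subfield, and \cite{BCG} for level one. For quasi-split classical groups, theorem \ref{t:main} should also be obtainable from Clozel's construction and automorphic descent \cite{GRS}. That route is not available for the exceptional groups.

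Fractional Eisenstein terms in a comparison of trace formulas are familiar from \cite{LL} and \cite{AC}. Brauer's congruence underlies the work of Treumann and Venkatesh \cite{TV} on functoriality modulo $p$. Here it serves only to show that a number in characteristic zero does not vanish.

We have not settled the problem in type $A$, nor for the groups of type $D$ which fail (H). For $SL(2n+1)$ over a field with no CM subfield, Hecke characters cannot suffice. An extension of odd degree of such a field again has no CM subfield, so no representation induced from a character is regular algebraic.

\begin{thebibliography}{BCG}

\bibitem[Ar]{Ar} J. Arthur, \emph{The invariant trace formula II. Global theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).

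\bibitem[Au]{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).

\bibitem[BS]{BS} D. Barbasch and B. Speh, \emph{Cuspidal representations of reductive groups}, arXiv preprint, October 2008.

\bibitem[BR]{BR} C. Bhagwat and A. Raghuram, \emph{Endoscopy and the cohomology of $GL(n)$}, Bull. Iranian Math. Soc. 43 (2017).

\bibitem[BLS]{BLS} A. Borel, J.-P. Labesse and J. Schwermer, \emph{On the cuspidal cohomology of $S$-arithmetic subgroups of reductive groups over number fields}, Compositio Math. 102 (1996).

\bibitem[Bo]{Bo} M. Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993).

\bibitem[BCG]{BCG} G. Boxer, F. Calegari and T. Gee, \emph{Cuspidal cohomology classes for $GL_n(\bZ)$}, J. Amer. Math. Soc. 38 (2025).

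\bibitem[Ca]{Ca} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[Cl1]{Cl1} L. Clozel, \emph{Changement de base pour les repr\'esentations temp\'er\'ees des groupes r\'eductifs r\'eels}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Cl2]{Cl2} L. Clozel, \emph{Th\'eor\`eme d'Atiyah--Bott pour les vari\'et\'es $p$-adiques et caract\`eres des groupes r\'eductifs}, M\'em. Soc. Math. France 15 (1984).

\bibitem[Cl3]{Cl3} L. Clozel, \emph{On limit multiplicities of discrete series representations in spaces of automorphic forms}, Invent. Math. 83 (1986).

\bibitem[Cl4]{Cl4} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups of $SL(2n)$ and the first Betti number of arithmetic $3$-manifolds}, Duke Math. J. 55 (1987).

\bibitem[Cl5]{Cl5} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem[CD]{CD} L. Clozel and P. Delorme, \emph{Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs II}, Ann. Sci. \'Ecole Norm. Sup. 23 (1990).

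\bibitem[DR]{DR} N. Darshan and A. Raghuram, \emph{Cuspidal cohomology of $GL(n)$ over a number field}, arXiv:2407.10859.

\bibitem[DM]{DM} P. Delorme and P. Mezo, \emph{A twisted invariant Paley--Wiener theorem for real reductive groups}, Duke Math. J. 144 (2008).

\bibitem[En]{En} T. Enright, \emph{Relative Lie algebra cohomology and unitary representations of complex Lie groups}, Duke Math. J. 46 (1979).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[He]{He} G. Henniart, \emph{Correspondance de Langlands--Kazhdan explicite dans le cas non ramifi\'e}, Math. Nachr. 158 (1992).

\bibitem[HS]{HS} K. Hiraga and H. Saito, \emph{On $L$-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

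\bibitem[Ko1]{Ko1} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[Ko2]{Ko2} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

\bibitem[Ko3]{Ko3} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[KR]{KR} R. Kottwitz and J. Rogawski, \emph{The distributions in the invariant trace formula are supported on characters}, Canad. J. Math. 52 (2000).

\bibitem[La]{La} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[LL]{LL} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $SL(2)$}, Canad. J. Math. 31 (1979).

\bibitem[LS]{LS} J.-P. Labesse and J. Schwermer, \emph{On liftings and cusp cohomology of arithmetic groups}, Invent. Math. 83 (1986).

\bibitem[Mu]{Mu} W. M\"uller, \emph{The trace class conjecture in the theory of automorphic forms}, Ann. of Math. 130 (1989).

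\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Tori in quasi-split groups}, J. Ramanujan Math. Soc. 19 (2004).

\bibitem[RS]{RS} J. Rohlfs and B. Speh, \emph{Automorphic representations and Lefschetz numbers}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[SR]{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem[Sh1]{Sh1} D. Shelstad, \emph{Characters and inner forms of a quasi-split group over $\bR$}, Compositio Math. 39 (1979).

\bibitem[Sh2]{Sh2} D. Shelstad, \emph{On geometric transfer in real twisted endoscopy}, Ann. of Math. 176 (2012).

\bibitem[Ti]{Ti} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9 (1966).

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

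\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. 53 (1984).

\bibitem[Wp]{Wp} J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue IV: transfert spectral archim\'edien}, arXiv:1403.1454.

\bibitem[Wa]{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\end{thebibliography}

\end{document}
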